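\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\numberwithin{equation}{section}
\def\fa{{\mathfrak a}}
\def\fg{{\mathfrak g}}
\def\cW{{\cal W}}
\def\End{{\rm End}}
\def\eps{\varepsilon}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\II}{{\mathbb I}}
\newcommand{\Rc}{\check R}
\newcommand{\finproof}{{\hfill \rule{5pt}{5pt}}}

\begin{document}

\begin{center}
{\Large \textsf{Classification of isotropic $R$-matrices and spin chains}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We classify the integrable $sl(2)$-invariant nearest-neighbour chains of arbitrary spin, and find that Kennedy's list is complete. For every simple Lie algebra, we show that an invariant regular $R$-matrix on an irreducible module, with Hermitian density and non-zero spin stiffness, comes from a Yangian.
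\end{abstract}

\noindent MSC number: 81R50, 17B37, 82B23

\section{Introduction}

A nearest-neighbour spin chain whose sites carry an irreducible module $V$ of a simple Lie algebra $\fg$ is called isotropic when its density $h\in\End(V\otimes V)$ commutes with $\fg$. It is integrable in the sense of Yang and Baxter when $h$ is the derivative of a regular $R$-matrix. For $\fg=sl(2)$ and $V$ of spin $s$, four families exist for every $s$: the permutation chain, the higher spin Heisenberg chain \cite{KRS}, the Temperley--Lieb chain \cite{BB}, and the chain with $so(2s+1)$ or $sp(2s+1)$ symmetry \cite{ZZ,AACFR}.

Kennedy \cite{Ken} showed that for $s\le 6$ there is only one further solution. It occurs at $s=3$ and is the $G_2$ solution of \cite{Ogi}. Batchelor and Yung \cite{BY} extended the search to $s\le 27/2$. To our knowledge, the completeness of this list for all $s$ has remained open. The dichotomy theorem of Shiraishi and Yamaguchi \cite{SY} reduces the existence of local conserved charges to one algebraic condition, but its explicit list covers the same range of spins.

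Our aim is to prove completeness for all spins, and to find out what replaces the list for other Lie algebras. Arnaudon, Avan, Cramp\'e, Frappat and Ragoucy \cite{AACFR} study
\begin{equation}\label{RPK}
R(u)=\II+\frac Pu-\frac K{u+\kappa}\;.
\end{equation}
They derive the Yang--Baxter equation from a few relations between $P$ and $K$, in which the superdimension is a mere parameter fixing $\kappa$. They then obtain the Yangian from the RTT relation. In our setting, the first projector by which $h$ departs from the permutation obeys the same relations on a suitable subspace, usually with a fractional superdimension, and this constrains $h$ strongly. For general $\fg$, we use their second step in reverse: the RTT relation of an unknown $R$-matrix produces a Yangian.

The closest earlier work on $sl(2)$ is that of Bytsko \cite{Byt}. The reduction to subspaces of fixed total spin, and the study there of the permutation together with one projector, are taken from it. It restricts the highest spectral coefficients and explains the exception at $s=3$. For general $\fg$, the passage from a solution with classical limit $\Omega/u$ to a Yangian goes back to Drinfel'd \cite{Dri}, see also \cite{Wen}. The new point here is that rationality and the classical limit are proved rather than assumed.

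Section 2 fixes the notation and computes a few recoupling coefficients. Section 3 contains the classification for $sl(2)$, with arbitrary complex couplings (Theorem \ref{main}). Section 4 treats all simple Lie algebras (Theorem \ref{yang}).

\section{General setting}

Let $\fg$ be a complex simple Lie algebra and $V$ a non-trivial irreducible finite-dimensional module, with highest weight $\lambda$ and unit highest vector $v$. Its Hermitian product is invariant under the compact form of $\fg$. We write $P$ for the flip of $V\otimes V$. An operator is \emph{invariant} if it commutes with $\fg$.

\begin{definition}
An $R$-matrix is an invariant operator $R(u)$ on $V\otimes V$, holomorphic near $u=0$, such that $R(0)=P$ and
\begin{equation}\label{YBE}
R_{12}(u)R_{13}(u+w)R_{23}(w)=R_{23}(w)R_{13}(u+w)R_{12}(u).
\end{equation}
We normalise it by $R(u)\,v\otimes v=v\otimes v$ and put $\Rc=PR$. Its density is $h=\Rc'(0)$.
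\end{definition}

The following facts are standard, see \cite{KS,Ken}.

\begin{proposition}\label{basic}
One has $\Rc(u)\Rc(-u)=\II$, and $h$ determines $R$. If $h$ is Hermitian, $R(u)$ is unitary for imaginary $u$. There is a two-site operator $X$ such that
\begin{equation}\label{Resh}
[h_{12}+h_{23},[h_{12},h_{23}]]=X_{23}-X_{12}\qquad\mbox{(Reshetikhin's condition).}
\end{equation}
\end{proposition}
\textbf{Proof:} equation (\ref{YBE}) is equivalent to
\[
\Rc_{12}(u)\Rc_{23}(u+w)\Rc_{12}(w)=\Rc_{23}(w)\Rc_{12}(u+w)\Rc_{23}(u).
\]
By Schur's lemma, the partial traces of an invariant two-site operator are scalars. Taking $w=-u$ therefore shows that $\Rc(u)\Rc(-u)$ is a scalar, which must be $1$. The derivative at $w=0$ gives
\[
\Rc_{12}^{-1}\Rc'_{12}-\Rc'_{23}\Rc_{23}^{-1}=\Rc_{23}h_{12}\Rc_{23}^{-1}-\Rc_{12}^{-1}h_{23}\Rc_{12}.
\]
The trace over the third space expresses $\Rc^{-1}\Rc'$ through $\Rc$ and $h$, up to a scalar fixed by the normalisation. This differential equation determines $R$. Since $\log\Rc=uh+u^3h_3+\cdots$ is odd, the order $u^2$ gives (\ref{Resh}) with $X=6h_3$. For Hermitian $h$, the solution $\Rc(\bar u)^*$ has the same density as $\Rc(u)$, so the two coincide and unitarity follows.
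\finproof

\medskip
Until the end of Section 3 we take $\fg=sl(2)$ and $N=2s$. We realise $V$ as the polynomials in $t$ of degree at most $N$, with generators $D=\partial$, $t\partial-N/2$ and $L=t^2\partial-Nt$. Then $V^{\otimes3}$ consists of polynomials in $x_1,x_2,x_3$, and we set
\[
x=x_1-x_2,\qquad y=x_2-x_3,\qquad z=x_3-x_1 .
\]
For $0\le k\le N$, the polynomial $x^k$ generates the component of spin $N-k$ of $V\otimes V$. We call $k$ its \emph{level} and $\Pi_k$ its projector. Thus $P=\sum_k\eps_k\Pi_k$ with $\eps_k=(-1)^k$.

We extend the scalar product of real polynomials bilinearly and denote it by $\langle\,,\rangle$. Invariant two-site operators are symmetric for it. The tensor $e\otimes f$ stands for the operator $e\,\langle f,\cdot\rangle$.

\begin{definition}
Let $W_n$ be the space of homogeneous elements of degree $n$ of $V^{\otimes3}$ killed by $D$. If $(\Pi_k)_{12}$ is non-zero on $W_n$, it has rank one there. We then let $e^k_3$ be a real unit vector in its image, and $e^k_1,e^k_2$ the successive images of $e^k_3$ under $x\to y\to z\to x$. We put $g_{lk}=\langle e^l_1,e^k_3\rangle$.
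\end{definition}
These vectors and real numbers depend on $n$, which will be clear from the context. The transposition fixing site $j$ multiplies $e^k_j$ by $\eps_k$, and exchanges the other two vectors up to the factor $\eps_k$.

For $n\le N$, the space $W_n$ consists of all forms of degree $n$ in $x,y$, and contains the levels $0,\dots,n$. Setting $x_3=0$ is injective on $W_n$ and sends $e_3^k$ to a multiple of $L^{n-k}x^k$. For $n=k,\ k+1,\ k+2$, the vector $e^k_3$ is therefore proportional to
\begin{equation}\label{vectors}
x^k,\qquad x^k(y-z),\qquad x^k\big((2N-2k-1)(y-z)^2-x^2\big).
\end{equation}
We write $N^{\underline k}=N(N-1)\cdots(N-k+1)$ and
\[
\zeta_k=(-1)^k\frac{N^{\underline k}}{(2N-k+1)^{\underline k}}\;.
\]
In particular $\zeta_N=\eps_N/(N+1)$, and
\[
\zeta_2=\frac{N}{2(2N-1)},\qquad \zeta_3=\frac{-N}{4(2N-3)},\qquad \zeta_5=\frac{-N(N-1)}{8(2N-5)(2N-7)}\;.
\]

\begin{proposition}\label{overlap}
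\emph{(a)} On $W_k$, $k\le N$, one has $g_{kk}=\zeta_k$.\\
\emph{(b)} On $W_{k+1}$, $k<N$, one has
\[
g_{kk}=\theta_k:=\zeta_k\Big(\frac{k-1}2+\frac{k(N-k+1)}N\Big).
\]
Hence $|\theta_k|>|\zeta_k|$ for $2\le k<N$.\\
\emph{(c)} On $W_5$, for $N\ge4$, one has $g_{33}=\zeta_3+\delta$ with
\[
\delta=-\frac{(N-6)(3N-7)}{4(2N-3)(2N-7)}\;.
\]
\emph{(d)} On $W_n$, $k<n\le N$, one has $g_{nk}\neq0$.
\end{proposition}
\textbf{Proof:} if $p(x_1,x_2)$ is homogeneous of degree $k\le N$, then $\Pi_kp=\varphi_k(p)\,x^k$, where
\[
\varphi_k(x_1^ax_2^{k-a})=(-1)^a\zeta_k\,\frac{N^{\underline k}}{N^{\underline a}\,N^{\underline{k-a}}}\;.
\]
Indeed this functional kills the image of $L$, and $\varphi_k(x^k)=1$ by the Chu--Vandermonde identity.

Now $(\Pi_k)_{12}e^l_1=g_{lk}e^k_3$. We compare the coefficients of $x_3^{n-k}$ on both sides, using (\ref{vectors}). These coefficients are
\[
\begin{array}{c|c|c}
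 &\mbox{in } e^k_1&\mbox{in } e^k_3\\ \hline
\mbox{(a)}& x_2^k& x^k\\
\mbox{(b)}& (1-k)x_2^k+2k\,x_1x_2^{k-1}& -2x^k\\
\mbox{(c)}& -4(N-1)x_2^3+12(2N-7)x_1^2x_2& 4(2N-7)x^3
\end{array}
\]
up to a common factor in each row. Applying $\varphi_k$ gives the three formulae. The inequality in (b) follows from $k(N-k+1)\ge N$. For (d), the coefficient of $x_3^{n-k}$ in $y^n$ is a non-zero multiple of $x_2^k$, and $\varphi_k(x_2^k)\ne0$.
\finproof

\section{Chains of spin $s$}

Put $d=N+1$, $\kappa=d/2-\eps_N$ and $\psi_k=\sum_{l=0}^{k-1}1/(N-l)$. Let $[a]=(a+u)/(a-u)$ and $2\cosh\eta=d$. The known solutions \cite{KRS,BB,ZZ,AACFR,Ogi} are listed below, with $\Rc$ given up to a scalar factor and $h$ up to a multiplicative and an additive constant:
\begin{equation}\label{list}
\begin{array}{c|l|l}
& h&\Rc(u)\\ \hline
\mbox{(i)}& P& \II+uP\\[1mm]
\mbox{(ii)}& P-\eps_N\frac d\kappa\,\Pi_N& \II+uP-\eps_N\frac{du}{u+\kappa}\,\Pi_N\\[1mm]
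\mbox{(iii)}& \Pi_N& \II+d\,\frac{\sinh u}{\sinh(\eta-u)}\,\Pi_N\\[1mm]
\mbox{(iv)}& \sum_k\psi_k\Pi_k& \sum_k[N][N-1]\cdots[N-k+1]\,\Pi_k\\[1mm]
\mbox{(v)}& \Pi_1+\frac14\Pi_3+\Pi_5+\frac76\Pi_6& \Pi_0+\Pi_2+\Pi_4+[2](\Pi_1+\Pi_5)\\
&& \qquad+[8]\Pi_3+[2][12]\Pi_6
\end{array}
\end{equation}
Row (v) exists only for $N=6$, and row (ii) is (\ref{RPK}). For $N=1$ all the densities are equivalent to $P$, and only row (i) is needed.

Let now $h$ be any invariant solution of (\ref{Resh}). By averaging over $SU(2)$ we may take $X$ invariant. Adding constants to $h$ and $X$, we write
\[
h=bP+\Gamma,\qquad \Gamma=\sum_{k\ge2}c_k\Pi_k,\qquad X=2b^2h+Y,\qquad Y=\sum_{k\ge1}y_k\Pi_k .
\]
Put $A=h_{12}$ and $B=h_{23}$. The left hand side of (\ref{Resh}) is $[A,[A,B]]-[B,[B,A]]$. We expand it using $P_{12}BP_{12}=P_{23}AP_{23}$, and find that (\ref{Resh}) is equivalent to
\begin{equation}\label{sym}
\Phi+Y_{12}=P_{13}\,(\Phi+Y_{12})\,P_{13},
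\end{equation}
where, with $P$ and $\Gamma$ acting on sites $1,2$,
\[
\Phi=(2bP\Gamma+\Gamma^2)B+B(2bP\Gamma+\Gamma^2)-2b(PB\Gamma+\Gamma BP)-2\Gamma B\Gamma .
\]

We shall also use the following observation.
\begin{quote}
$(*)$ If an invariant operator $Z$ satisfies $Z_{12}=Z_{23}$ on $W_0,\dots,W_n$, with $n\le N$, then its eigenvalues at the levels $0,\dots,n$ are equal.
\end{quote}
It follows by induction on the level, since $x^k$ and $y^k$ are not proportional for $k\ge1$.

\begin{proposition}\label{constraint}
Let $S$ be a set of levels occurring in $W_n$, containing all those with $c_k\ne0$ or $y_k\neq0$. Suppose that the vectors $e^k_1,e^k_3$, $k\in S$, are linearly independent, and let $U$ be their span.\\
\emph{(a)} If $b\neq0$, $k\in S$ and $c_k\ne0$, then $U$ contains
\[
p_k=(2b+\eps_kc_k)\,e^k_2-2\sum_{l\in S}\eps_lc_l\,g_{lk}\,e^l_2 .
\]
\emph{(b)} If $b=0$, then $A^2B=AB^2$ and $2ABA=Y_{12}$ on $W_n$.
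\end{proposition}
\textbf{Proof:} one has
\[
Be^k_3=b\eps_ke^k_2+\sum_lc_lg_{lk}e^l_1,\qquad
P_{12}Be^k_3=b\,e^k_1+\sum_l\eps_lc_lg_{lk}e^l_2 .
\]
Consequently
\[
\Phi+Y_{12}\equiv\sum_{k\in S}bc_k\,(e^k_3\otimes p_k+p_k\otimes e^k_3)\quad\mbox{modulo } U\otimes U .
\]
The space $U$ is stable under $P_{13}$. In (\ref{sym}) we project the second tensor factor onto $W_n/U$. The left hand side becomes $\sum bc_k\,e^k_3\otimes p_k$, while the first factors on the right are combinations of the $e^k_1$. Both sides must vanish, which is (a).

For $b=0$, write $U=U_3\oplus U_1$ according to the lower index. The components of (\ref{sym}) in $U_3\otimes U_1$ and $U_3\otimes U_3$ are the two equations of (b).
\finproof

\begin{proposition}\label{first}
Suppose $\Gamma\ne0$ and let $m\geq2$ be the least level with $c_m\ne0$. Then $y_k=0$ for $k<m$, and either $b=0$ or
\begin{equation}\label{brauer}
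2b+\eps_mc_m(1-2\zeta_m)=0 .
\end{equation}
\end{proposition}
\textbf{Proof:} on $W_k$ with $k<m$ one has $\Phi=0$, so $(*)$ gives $y_k=0$. On $W_m$ we apply Proposition \ref{constraint}(a) with $S=\{m\}$. The forms $x^m,y^m,z^m$ are independent, so the coefficient of $e^m_2$ in $p_m$ vanishes.
\finproof

\medskip\noindent
\textbf{Remark:} on $W_m$ the operator $K=\eps_m\Pi_m/\zeta_m$ satisfies
\[
PK=\eps_mK,\qquad K^2=\eps_m\zeta_m^{-1}K,\qquad K_{12}P_{23}K_{12}=K_{12},
\]
and $P_{12}K_{23}K_{12}=\eps_mK_{13}K_{12}$. These are relations of \cite{AACFR}, with superdimension $1/\zeta_m$. Equation (\ref{brauer}) is the condition found there for $\kappa$, namely $2\kappa=\eps_m(\zeta_m^{-1}-2)$.

\medskip
The next statement tells us when two solutions can separate. For $1\le j\le N$, let $t_j$ be the value of the polynomial $h\,x_2^j$ at $(x_1,x_2)=(1,0)$. It depends only on the levels up to $j$, and does not change when a constant is added to $h$.

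\begin{proposition}\label{branch}
Let two invariant solutions $h,\tilde h$ of (\ref{Resh}) agree at all levels below $k$ and differ at level $k$, where $3\le k\le N$. Then $t_j=\pm t_{k-j}$ for $1\le j\le k-1$.
\end{proposition}
\textbf{Proof:} we work on $W_k$ and drop the superscript $k$. There $\tilde A=A+\sigma\,e_3\otimes e_3$ and $\tilde B=B+\sigma\,e_1\otimes e_1$ with $\sigma\neq0$. By $(*)$ we may assume that $\tilde X-X$ vanishes at the levels below $k$.

Let $Q$ be the orthogonal projector onto $\{e_1,e_3\}^\perp$. Subtract the two conditions (\ref{Resh}) and multiply by $Q$ on both sides. The right hand side vanishes. Since $Q\tilde A^j=QA^j$ and $Q\tilde B^j=QB^j$, only the terms $ABA$ and $BAB$ contribute on the left, and
\[
QAe_1\otimes QAe_1=QBe_3\otimes QBe_3 .
\]
Thus $Ay^k\equiv\pm Bx^k$ modulo the span of $x^k$ and $y^k$. As $h$ commutes with translations,
\[
Ay^k=\sum_j\binom kj t_j\,x^jy^{k-j},\qquad Bx^k=\sum_j\binom kj t_j\,y^jx^{k-j},
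\]
where $t_0$ is the eigenvalue at level $0$. It remains to compare coefficients.
\finproof

\begin{theorem}\label{main}
Let $V$ be the $sl(2)$-module of spin $s\ge1/2$. A non-scalar invariant operator $h$ on $V\otimes V$ satisfies Reshetikhin's condition if and only if, up to a multiplicative and an additive constant, it is one of the densities (\ref{list}). Every $R$-matrix other than $R(u)=P$ appears in (\ref{list}), up to a scalar factor and a rescaling of $u$.
\end{theorem}
\textbf{Proof:} the listed densities satisfy (\ref{Resh}) by Proposition \ref{basic}, which also reduces the second assertion to the first. Let $h$ be a solution. If $\Gamma=0$ we are in case (i). Otherwise let $m$ be as in Proposition \ref{first}. If $m=N$, that proposition gives (iii) for $b=0$, and (ii) for $b\neq0$. From now on $2\le m<N$.

On $W_{m+1}$, the vectors $e^m_j,e^{m+1}_j$ span $x^mW_1$, $y^mW_1$, $z^mW_1$ for $j=3,1,2$ respectively. The first two spaces meet trivially, because $2m>m+1$. Hence Proposition \ref{constraint} applies there with $S=\{m,m+1\}$ and $U=x^mW_1\oplus y^mW_1$. We put $g=g_{m+1,m}$, which is real and non-zero.

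\medskip
\emph{Step 1: $b\neq0$.} Suppose that $b=0$. On $W_m$, Proposition \ref{constraint}(b) gives $y_m=2c_m^3\zeta_m^2$. On $W_{m+1}$ it gives
\[
c_mc_{m+1}(c_m-c_{m+1})\,g=0,\qquad y_m=2c_m^2\,(c_m\theta_m^2+c_{m+1}g^2).
\]
So $c_{m+1}/c_m$ is $0$ or $1$, and $\zeta_m^2=\theta_m^2+(c_{m+1}/c_m)g^2\ge\theta_m^2$. This contradicts Proposition \ref{overlap}(b). Therefore $b\ne0$ and (\ref{brauer}) holds.

\medskip
\emph{Step 2: $m\le3$.} By apolarity, the annihilator of $x^mW_1+y^mW_1+z^mW_1$ is the space of binary forms of degree $m+1$ with three prescribed double zeros. This sum thus has dimension $\min(6,m+2)$. For $m\ge4$ it is direct, so $p_m=0$ on $W_{m+1}$. The coefficient of $e_2^m$ in $p_m$ gives
\[
2b+\eps_mc_m(1-2\theta_m)=0 .
\]
Together with (\ref{brauer}) this forces $\theta_m=\zeta_m$, which is false.

\medskip
\emph{Step 3: $m=2$ leads to (iv).} Equation (\ref{brauer}) fixes $c_2/b$, since $2\zeta_2\neq1$. The solution (iv) also has $b\neq 0$ and $m=2$. After rescaling and adding a constant, $h$ therefore agrees at levels $0,1,2$ with $H=2\sum\psi_k\Pi_k$.

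To compute the $t_j$ of $H$ we use a formula known from \cite{Der}. On polynomials of total degree at most $N$, define
\[
H^{(1)}x_2^ax^j=\psi_j\,x_2^ax^j,\qquad H^{(2)}x_1^ax^j=\psi_j\,x_1^ax^j .
\]
One has $L\,x_2^ax^j=(a+2j-2N)x_2^{a+1}x^j+(j-N)x_2^ax^{j+1}$. It follows that $[H^{(1)},L]=-x$ in degrees below $N$, and by symmetry $[H^{(2)},L]=x$. The sum $H^{(1)}+H^{(2)}$ thus commutes with $L$ and multiplies $x^k$ by $2\psi_k$, so it equals $H$ in degrees up to $N$. Expanding $x_2^j=(x_1-x)^j$ we get
\[
t_j=\sum_{i=0}^j(-1)^i\binom ji\psi_i=\frac{(-1)^j}{N\binom{N-1}{j-1}}\;.
\]
For $3\le k\le N$ one has $\binom{N-1}{k-2}>1$, hence $t_1\ne\pm t_{k-1}$. By Proposition \ref{branch}, $h=H$.

\medskip
\emph{Step 4: $m=3$ leads to (v).} Here $N\ge4$, and (\ref{brauer}) reads $2b=c_3(1-2\zeta_3)$. An antisymmetric element of $W_n$ is $xyz$ times a symmetric element of degree $n-3$. There is none in $W_4$, and those of $W_5$ are the multiples of $xyz(x^2+y^2+z^2)$.

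On $W_4$ we deduce $e^3_1+e^3_2+e^3_3=0$. By the dimension count of Step 2, $U\cap z^3W_1$ is the line through $e^3_2$. The condition $p_3\in U$ then gives $c_4g=0$, so $c_4=0$. All the terms of (\ref{sym}) other than those containing $y_4$ now involve only $e^3_1$ and $e^3_3$. Hence $y_4=0$ as well.

We pass to $W_5$. If $N=4$ we take $S=\{3\}$. By (\ref{vectors}) the $e^3_j$ are proportional to $xyz$ times $x^2,y^2,z^2$, so they are independent. As $p_3=2c_3\delta\,e^3_2$, we need $\delta=0$, which fails for $N=4$.

If $N\ge5$ we take $S=\{3,5\}$. The vectors $e^3_3,e^5_3$ span $x^3\,{\rm span}\{x^2,(x+2y)^2\}$, and $e^3_1,e^5_1$ are divisible by $y^3$. These four vectors are therefore independent. The part of $-z^5$ divisible by $x^3$ is $x^3(x^2+5xy+10y^2)$, which shows that $e^5_2\notin U$.

The sums $\sum_je^3_j$ and $\sum_je^5_j$ are antisymmetric and the second is non-zero, so
\[
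\sum_je^3_j=\rho\sum_je^5_j
\]
for some $\rho$. Put $\phi=g_{53}=g_{35}\ne0$. Scalar products with $e^3_3$ and $e^5_3$ give
\[
1+2\zeta_3+2\delta=2\rho\phi,\qquad 2\phi=\rho\,(1+2\zeta_5).
\]
In particular $\rho\neq0$. Modulo $U$ we have $e^3_2\equiv\rho\,e^5_2$. The condition on $p_3=2c_3\delta\,e^3_2+2c_5\phi\,e^5_2$ becomes
\begin{equation}\label{eqA}
c_5(1+2\zeta_5)=-2c_3\delta .
\end{equation}
Suppose that $c_5\ne0$. The condition on $p_5=2c_3\phi\,e^3_2+(2b-c_5+2c_5\zeta_5)\,e^5_2$ becomes
\[
c_5(1-2\zeta_5)=2c_3(1+\delta).
\]
Adding this to (\ref{eqA}) gives $c_5=c_3$, and then $1+2\zeta_5+2\delta=0$. But
\[
1+2\zeta_5+2\delta=\frac{3N(3N-7)}{4(2N-3)(2N-5)}\neq0 .
\]
Hence $c_5=0$, and (\ref{eqA}) gives $\delta=0$, that is $N=6$.

For $N=6$ we have $\zeta_3=-1/6$ and $c_3=3b/2$. After rescaling and adding a constant, $h$ agrees with (v) at all levels up to $5$. The polynomial $\Pi_3x_2^4$ is a multiple of $(x_1+x_2)x^3$, and its image under $D$ is $4\zeta_3x^3$. It thus equals $2\zeta_3(x_1+x_2)x^3$, so that
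\[
t_2=b,\qquad t_4=b+2\zeta_3c_3=b/2 .
\]
Proposition \ref{branch} with $k=6$ shows that $h$ agrees with (v) at the last level too.
\finproof

\medskip\noindent
\textbf{Remark:} rows (ii) and (iv) are equivalent for $s=1$. The number of inequivalent solutions is thus one for $s=1/2$, three for $s=1$, five for $s=3$, and four for every other spin.

\section{Yangians}

We return to an arbitrary simple $\fg$, with Chevalley generators $E_i,F_i$, simple roots $\alpha_i$ and labels $\lambda_i=\lambda(\alpha_i^\vee)$. The \emph{depth} of a weight $\nu$ of $V$ is the height of $\lambda-\nu$. The \emph{level} of a weight $\mu$ of $V\otimes V$ is the height of $2\lambda-\mu$.

For $\lambda_i>0$, the weight space $2\lambda-\alpha_i$ is spanned by $v\otimes F_iv$ and $F_iv\otimes v$. On it $\Rc(u)=(\II+f_i(u)P)/(1+f_i(u))$ for some function $f_i$. In weight $3\lambda-\alpha_i$, equation (\ref{YBE}) says that $f_i$ is additive. Therefore
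\begin{equation}\label{level1}
R(u)=\frac{P+\gamma_iu}{1+\gamma_iu}\qquad\mbox{in weight }2\lambda-\alpha_i ,
\end{equation}
where $-2\gamma_i$ is the eigenvalue of $h$ on the component of highest weight $2\lambda-\alpha_i$.

\begin{definition}
The $R$-matrix is called stiff if $\gamma_i\neq0$ for every $i$ with $\lambda_i>0$.
\end{definition}
The $\gamma_i$ are the hopping amplitudes of the magnons $F_iv$. For instance, $R$ is stiff whenever the kernel of $h$ is just the component of highest weight $2\lambda$. For $sl(2)$, stiffness means $b\ne0$.

Let $\mu$ have level at least $2$, and let $M$ be the space of highest vectors of weight $\mu$ in $V\otimes V$. Write $\xi\in M$, $\xi\ne0$, as
\begin{equation}\label{xi}
\xi=v\otimes a+\sum_{\lambda_i>0}F_iv\otimes a_i+\cdots,
\end{equation}
where the omitted terms have a first factor of depth at least $2$. Then $a\neq0$, since the first factors of least depth in $\xi$ must be killed by all the $E_i$. The vector $a$ has positive depth, so $E_ia\neq0$ for some $i$. From $E_i\xi=0$ we get $\lambda_i>0$ and $a_i=-E_ia/\lambda_i\ne0$. This $a_i$ has positive depth too.

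Let $\cW$ be the space of weight $\mu+\lambda$ in $V^{\otimes3}$. Let $\iota_{ab}:M\to\cW$ place $\xi$ in the sites $a,b$ and $v$ in the remaining site. Two sites of a vector of $\cW$ always carry a weight $\ge\mu$. Hence, on $\cW$,
\[
R_{ab}(u)=R^0_{ab}(u)+\iota_{ab}\,G(u)\,\iota_{ab}^*,\qquad G(u)=R(u)|_M-\II ,
\]
where $R^0$ acts as $R$ on the components of smaller level, and as the identity on the component of $M$.

Let $Q_1,Q_{12},Q_{13}$ be the orthogonal projectors of $\cW$ onto the tensors whose indicated factors all have positive depth. They satisfy
\begin{equation}\label{kill}
Q_1\iota_{23}=0,\qquad Q_{13}\iota_{12}=Q_{13}\iota_{23}=0,\qquad Q_{12}\iota_{13}=Q_{12}\iota_{23}=0 .
\end{equation}
By (\ref{xi}), the maps $Q_1\iota_{12}$, $Q_{12}\iota_{12}$ and $Q_{13}\iota_{13}$ are injective.

\begin{proposition}\label{rational}
A stiff $R$-matrix is a rational function of $u$.
\end{proposition}
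\textbf{Proof:} we use induction on the level, starting from (\ref{level1}). Assume that $R^0$ is rational. By (\ref{kill}), equation (\ref{YBE}) implies
\[
Q_{13}R^0_{12}(u)R_{13}(u+w)R^0_{23}(w)Q_1=Q_{13}R^0_{23}(w)R_{13}(u+w)R_{12}(u)Q_1 .
\]
Fix a small $u\ne0$. This is an inhomogeneous linear system for $G(u+w)$, whose coefficients are rational in $w$ and regular at $w=0$.

At $w=0$ we may replace $R^0_{23}$ by $P_{23}$ on both sides. Since $P_{23}\iota_{13}=\iota_{12}$, the linear part of the system becomes
\[
G\longmapsto\big(Q_{13}R_{12}(u)\iota_{13}\big)\,G\,\big(\iota_{12}^*Q_1\big).
\]
The last factor is surjective. The first one is injective: by (\ref{level1}) and (\ref{xi}), $R_{12}(u)\iota_{13}\xi$ has the non-zero component
\[
\frac{\gamma_iu}{1+\gamma_iu}\;F_iv\otimes v\otimes a_i ,
\]
which $Q_{13}$ keeps. The linear part is thus injective at $w=0$, and Cramer's rule shows that $G(u+w)$ is rational in $w$.
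\finproof

\begin{proposition}\label{limit}
If $R$ is stiff and $h$ is Hermitian, then $R(u)\to\II$ as $u\to\infty$.
\end{proposition}
\textbf{Proof:} $R$ is rational and unitary on the imaginary axis. It therefore has a unitary limit at infinity, which solves the constant Yang--Baxter equation. By (\ref{level1}) this limit is the identity at levels $0$ and $1$. Assume that it is the identity at all levels below that of $\mu$, and put $G=G(\infty)$.

Multiply the constant equation by $Q_{13}$ on the left and by $Q_{12}$ on the right. By (\ref{kill}) there remains
\[
(Q_{13}\iota_{13})\;G\,\zeta\,G\;(\iota_{12}^*Q_{12})=0,\qquad \zeta=\iota_{13}^*\iota_{12},
\]
and so $G\zeta G=0$. Now $\langle\xi,\zeta\xi\rangle=\|a'\|^2$ for the Hermitian product, where $a'\otimes v$ is the component of $\xi$ with second factor $v$. By (\ref{xi}) applied to $P\xi$, the operator $\zeta$ is positive definite. As $\II+G$ is unitary, $G$ is normal and $\ker G=\ker G^*$. Hence $G^*\zeta G=0$, and $G=0$.
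\finproof

\medskip
We recall the following facts from \cite{Dri} and \cite[Chapter 12]{CP}. Let $\fa$ be simple, with Casimir tensor $\Omega$. Let $\cal F$ be the algebra generated by $U(\fa)$ and elements $J(X)$, linear in $X\in\fa$, with $[X,J(X')]=J([X,X'])$. It has shifts $J(X)\mapsto J(X)+uX$, and a coproduct for which $\fa$ is primitive and
\[
\Delta J(X)=J(X)\otimes1+1\otimes J(X)+\tfrac12[X\otimes1,\Omega].
\]
Let $\Xi$ be the kernel of the bracket $\Lambda^2\fa\to\fa$. For $\fa\ne sl(2)$, the Yangian $Y(\fa)$ is the quotient of $\cal F$ by the elements
\[
Z(\omega)=\sum_l[J(X_l),J(X'_l)]-C(\omega),\qquad\omega=\sum_lX_l\wedge X'_l\in\Xi ,
\]
where $C:\Xi\to U(\fa)$ is a certain equivariant linear map.

The $Z(\omega)$ are fixed by the shifts. They are also primitive. Indeed $\Delta Z-Z\otimes1-1\otimes Z$ has degree at most one in $J$ and vanishes in $Y(\fa)^{\otimes2}$, so it is zero by the Poincar\'e--Birkhoff--Witt theorem.

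Finally, let $V$ be an irreducible finite-dimensional $Y(\fa)$-module. The tensor product of two shifts of $V$ is irreducible for generic parameters. An operator intertwining $\Delta$ and $\Delta^{op}$ on it is therefore proportional to the image of the universal $R$-matrix.

\begin{theorem}\label{yang}
Let $R$ be a stiff $R$-matrix with Hermitian density. There exist a simple Lie algebra $\fa$ with $\fg\subset\fa\subset sl(V)$, and an action of $Y(\fa)$ on $V$ extending that of $\fa$, with the following property. Up to a scalar factor and a rescaling of $u$, $R(u)$ is the image in $\End(V\otimes V)$ of the universal $R$-matrix of $Y(\fa)$.
\end{theorem}
\textbf{Proof:} let $\fa$ be the Lie algebra of all $X\in sl(V)$ such that $X_1+X_2$ commutes with every $R(u)$. It contains $\fg$, so it acts irreducibly and is semisimple. It is simple, because a tensor product of two non-trivial $\fg$-modules is reducible. We define $\Omega$ by means of the trace form of $V$.

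By Propositions \ref{rational} and \ref{limit}, $R(u)=\II+r/u+r'/u^2+\cdots$ at infinity. Put $T_a(u)=R_{0a}(\tau-u)$. Then (\ref{YBE}) is the RTT relation
\[
T_1(u_1)T_2(u_2)\,R_{12}(u_1-u_2)=R_{12}(u_1-u_2)\,T_2(u_2)T_1(u_1),
\]
which we expand in $\tau^{-1}$.

At first order, $r_{01}+r_{02}$ commutes with $R_{12}$, so $r\in\End V\otimes(\fa\oplus\CC)$. The relation $\Rc(u)\Rc(-u)=\II$ gives $r_{21}=r_{12}$, and $r$ is $\fa$-invariant. Hence $r=c\,\Omega+c'$, where $c\ne0$ by (\ref{level1}). Rescaling $u$ and multiplying $R$ by a scalar function, we may assume $r=\Omega$.

Put $j=r'-\Omega^2/2$. At second order, after removing $\frac12(\Omega_{01}+\Omega_{02})^2$, which commutes with $R_{12}$, we obtain
\[
\big(\Sigma+\tfrac12[\Omega_{01},\Omega_{02}]\big)R_{12}=R_{12}\big(\Sigma-\tfrac12[\Omega_{01},\Omega_{02}]\big),
\]
with $\Sigma=j_{01}+j_{02}+u_1\Omega_{01}+u_2\Omega_{02}$. For $X\in\fa$ define $J(X)={\rm tr}_0(X_0\,j_{01})$. This map is equivariant, so it makes $V$ an $\cal F$-module. One has
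\[
{\rm tr}_0(X_0\Omega_{01})=X_1,\qquad {\rm tr}_0\big(X_0[\Omega_{01},\Omega_{02}]\big)=-[X_1,\Omega_{12}].
\]
It follows that $R(u_1-u_2)$ intertwines $\Delta$ and $\Delta^{op}$ on the tensor product of the shifts of $V$ by $u_1$ and $u_2$.

It remains to see that $\cal F$ acts through $Y(\fa)$. If $\fa=sl(2)$, the adjoint module occurs once in $\End V$. Then $J(X)$ is a fixed multiple of $X$, and $V$ is an evaluation module.

Otherwise, since $Z(\omega)$ is primitive and fixed by the shifts, $Z(\omega)_1+Z(\omega)_2$ commutes with $R(u)$. By the definition of $\fa$, the elements $Z(\omega)$ thus give an equivariant map $\Xi\to\fa\oplus\CC$. The Casimir operator acts on $\Xi$ by twice its value on $\fa$ \cite{Kos}, so this map is zero.
\finproof

\medskip\noindent
\textbf{Remark:} for $\fg=sl(2)$, the simple algebras between $\fg$ and $sl(V)$ are $sl(d)$, $so(d)$ or $sp(d)$, $sl(2)$ itself, and $G_2$ when $d=7$ \cite{Dyn}. They account for the rows (i), (ii), (iv) and (v) of (\ref{list}). For $s\ge1$, the Temperley--Lieb row is the only one which is not stiff. In higher rank we have not classified the solutions which are not stiff, and for non-Hermitian stiff solutions we have only proved rationality.

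\begin{thebibliography}{99}

\bibitem{AACFR} D. Arnaudon, J. Avan, N. Cramp\'e, L. Frappat and E. Ragoucy, \textsl{$R$-matrix presentation for (super) Yangians $Y(\fg)$,} J. Math. Phys. \textbf{44} (2003) 302, \texttt{math.QA/0111325}.

\bibitem{BB} M.T. Batchelor and M.N. Barber, \textsl{Spin-$s$ quantum chains and Temperley--Lieb algebras,} J. Phys. \textbf{A23} (1990) L15.

\bibitem{BY} M.T. Batchelor and C.M. Yung, \textsl{Integrable $su(2)$-invariant spin chains and the Haldane conjecture,} \texttt{cond-mat/9406072}.

\bibitem{Byt} A.G. Bytsko, \textsl{On higher spin $U_q(sl_2)$-invariant $R$-matrices,} St. Petersburg Math. J. \textbf{17} (2006) 393, and \textsl{On one ansatz for $sl_2$-invariant $R$-matrices,} J. Math. Sci. \textbf{143} (2007) 2754.

\bibitem{CP} V. Chari and A. Pressley, \textsl{A guide to quantum groups,} Cambridge University Press, 1994.

\bibitem{Der} S.E. Derkachov, \textsl{Baxter's $Q$-operator for the homogeneous XXX spin chain,} J. Phys. \textbf{A32} (1999) 5299.

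\bibitem{Dri} V.G. Drinfel'd, \textsl{Hopf algebras and the quantum Yang--Baxter equation,} Soviet Math. Dokl. \textbf{32} (1985) 254, and \textsl{Quantum groups,} Proc. Int. Cong. Math. Berkeley (1986) 798.

\bibitem{Dyn} E.B. Dynkin, \textsl{Maximal subgroups of the classical groups,} Trudy Moskov. Mat. Obshch. \textbf{1} (1952) 39.

\bibitem{Ken} T. Kennedy, \textsl{Solutions of the Yang--Baxter equation for isotropic quantum spin chains,} J. Phys. \textbf{A25} (1992) 2809.

\bibitem{Kos} B. Kostant, \textsl{Eigenvalues of a Laplacian and commutative Lie subalgebras,} Topology \textbf{3}, suppl. 2 (1965) 147.

\bibitem{KRS} P.P. Kulish, N.Yu. Reshetikhin and E.K. Sklyanin, \textsl{Yang--Baxter equation and representation theory I,} Lett. Math. Phys. \textbf{5} (1981) 393.

\bibitem{KS} P.P. Kulish and E.K. Sklyanin, \textsl{Quantum spectral transform method. Recent developments,} Lecture Notes in Phys. \textbf{151} (1982) 61.

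\bibitem{Ogi} E.I. Ogievetsky, \textsl{Factorized $S$-matrix with $G_2$ symmetry,} J. Phys. \textbf{G12} (1986) L105.

\bibitem{SY} N. Shiraishi and M. Yamaguchi, \textsl{Dichotomy theorem separating complete integrability and non-integrability of isotropic spin chains,} arXiv preprint (2025).

\bibitem{Wen} C. Wendlandt, \textsl{The $R$-matrix presentation for the Yangian of a simple Lie algebra,} Commun. Math. Phys. \textbf{363} (2018) 289.

\bibitem{ZZ} A.B. Zamolodchikov and Al.B. Zamolodchikov, \textsl{Relativistic factorized $S$-matrix in two dimensions having $O(N)$ isotopic symmetry,} Nucl. Phys. \textbf{B133} (1978) 525.

\end{thebibliography}
\end{document}
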